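\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cQ}{\mathcal Q}\newcommand{\sD}{\mathscr D}
\newcommand{\bO}{\mathbf O}\newcommand{\bB}{\mathbf B}\newcommand{\bG}{\mathbf G}
\newcommand{\sP}{\mathsf P}\newcommand{\sI}{\mathsf I}\newcommand{\sT}{\mathsf T}
\newcommand{\tK}{\widetilde K}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\kr}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\sech}{\operatorname{sech}}

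\begin{document}

\noindent{\LARGE\bf On the failure of asymptotic abelianness for the quantum Heisenberg model in arbitrary dimension}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\small{\bf Abstract}.
We study commutators at large times in the isotropic nearest neighbour Heisenberg model on $\Z^d$. We prove that, for every $d\geq2$ and every spin, the dynamics is not asymptotically abelian in norm. This answers Problem 2C of Simon's 1984 list in all dimensions. In fact, there are local unitaries $A$ for which $\|[\alpha_t(A),A]\|$ is arbitrarily close to the maximal value $2$ at all large times. The mechanism resembles the resonant pair creation by which a spatially extended perturbation destroys return to equilibrium in the work of Drago, Faldino and Pinamonti \cite{DFP}. Here the perturbation is a standing spin wave, which amplifies its own zero-point fluctuations. From dimension four on, these fluctuations no longer dominate the short distance corrections to spin wave theory. We remove the corrections by a normal form of arbitrarily high order.}

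\section{Introduction}

Much of the algebraic theory of equilibrium rests on the assumption that observables separated by a long time commute. A $C^*$-dynamical system $(\mathscr A,\alpha)$ is {\bf asymptotically abelian} if
\begin{equation}\label{eq:AA}
\lim_{|t|\to\infty}\|[\alpha_t(A),B]\|=0,\qquad A,B\in\mathscr A,
\end{equation}
and it is {\bf $L^1$-asymptotically abelian} if these norms are integrable in time for $A,B$ in a dense subalgebra. Robinson \cite{Ro} derived return to equilibrium from the second condition. Haag, Kastler and Trych-Pohlmeyer \cite{HKT} and Bratteli, Kishimoto and Robinson \cite{BKR} used assumptions of this type to relate stability to the KMS condition, see also \cite{BR}.

The conditions hold for the even observables of a free Fermi gas \cite{BM}, and \eqref{eq:AA} holds for the even observables of the generic XY chain \cite{Ar}. For interacting systems, the Lieb--Robinson bound \cite{LR} gives decay only outside a cone, and Ampelogiannis and Doyon \cite{AD} obtained ergodic averages along almost every ray. Neither result decides \eqref{eq:AA}. In Problem 2C of \cite{Si}, Simon asked for a proof or a disproof of asymptotic abelianness for the multidimensional quantum Heisenberg model.

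In this paper we disprove it, in the norm sense \eqref{eq:AA}, for every $d\geq2$ and every spin $s$. We show in Theorem \ref{th:main} that for every $\varepsilon>0$ there are a finite cube $\Lambda$ and $\gamma\in\R$ such that
\begin{equation}\label{eq:main}
\liminf_{|t|\to\infty}\|[\alpha_t(A),A]\|\geq2-\varepsilon,\qquad A=\exp\Big(i\gamma\sum_{x\in\Lambda}S^3_x\Big).
\end{equation}

The mechanism has a parallel in the work of Drago, Faldino and Pinamonti \cite{DFP}. They proved that the dispersion of a massive field yields return to equilibrium under spatially compact perturbations, and that this fails in the adiabatic limit. An extended quadratic perturbation couples modes of opposite momenta resonantly, so that decay is replaced by secular growth. Free magnons disperse in the same way. However, the norm in \eqref{eq:AA} is a supremum over states, and so the extended perturbation can be supplied by the state. We use a standing spin wave of wavelength $\ell\gg1$, for which the secular growth becomes exponential. It amplifies one canonical variable in the future and the conjugate variable in the past. After a time of order $\ell^2\log\ell$ both can be read from a fixed block of spins, and this gives \eqref{eq:main}.

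That classical instability produces large commutators is a familiar semiclassical picture \cite{LO,CDP,XSC}, and rigorous upper bounds are known at large spin \cite{YL}. Here the spin is fixed. In that regime, spin wave theory has been justified for the low temperature free energy \cite{CGS} and for two-magnon wave packets on the chain \cite{KNPP}. We need it in the presence of about $\ell^d$ magnons.

The main obstacle depends on the dimension. The zero-point fluctuations which have to be amplified have relative size $\ell^{-d/2}$. A slowly varying product state also creates magnon pairs at the lattice scale, and these displace the unstable mode by a relative amount $\ell^{-2}$. For $d\geq4$ an energy estimate around a product state therefore cannot resolve the signal. We remove the pairs, and all the clusters which they generate, up to a length $r$. The expansion which does this gains a power of $\ell$ at each step if $r^2/\ell$ is a negative power of $\ell$, and what it leaves is harmless if $(\ell/r)^{d-2}\ll\ell^{d/2}$. These two requirements are compatible in every dimension.

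The expansion is a local Schrieffer--Wolff transformation in the spirit of \cite{BDL,ADHH}. The missing spectral gap is replaced by the stirring process, whose relation with the ferromagnet is classical \cite{To}. The passage from linear to nonlinear instability is modelled on \cite{GS,Gr}, with a damped evolution in place of the stopping time of a classical argument.

Section 2 introduces the model and the unstable wave. Section 3 contains the normal form, and in Section 4 we follow the fluctuations until they are macroscopic. The main theorem is proved in Section 5. Open questions are listed in Section 6, and the operator inequalities used along the way are proved in the appendix.

\section{The Heisenberg model and its spin waves}

\subsection{The algebra and the fluctuation fields}

Fix $d\geq2$ and $s\in\{\frac12,1,\frac32,\dots\}$. Let $\mathscr A$ be the quasi-local algebra of spins $\mathbf S_x$ of length $s$ on $\Z^d$, and let $\alpha_t$ be generated by
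\[
H=\sum_{\langle x,y\rangle}\big(s^2-\mathbf S_x\cdot\mathbf S_y\big),
\]
where the sum runs over nearest neighbours. Any other non-zero coupling constant, of either sign, only rescales the time.

We realize each spin as the symmetric part of $2s$ spins $\frac12$. These are placed at the {\bf sites} $u\in\Z^d\times\{1,\dots,2s\}$, whose two components are called position and layer. Let $a_u$ be the raising operator at $u$, let $n_u=a_u^*a_u$, and let $Q_{uv}$ be the singlet projection, so that $1-2Q_{uv}$ is the transposition. A {\bf bond} $e$ is a pair of sites with adjacent positions. Then $H=\sum_eQ_e$.

We work in the Hilbert space generated by the vector $\Omega$ with all spins up. There $H$ implements $\alpha$, commutes with $\cN=\sum_un_u$, and satisfies $0\leq H\leq C\cN$. All vectors belong to $\mathcal D=\bigcap_kD(\cN^k)$. All the generators below are invariant under permutations of sites with the same position. Hence the vectors which we evolve stay in the symmetric subspace, which carries a representation of $\mathscr A$.

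The operators $q_x=S^1_x/\sqrt s$, $p_x=S^2_x/\sqrt s$ and $n_x=s-S^3_x$ satisfy
\begin{equation}\label{eq:ccr}
[q_x,p_x]=i(1-n_x/s),\qquad[n_x,q_x]=-ip_x,\qquad[n_x,p_x]=iq_x .
\end{equation}
For a large real number $\ell$ and a Schwartz function $f:\R^d\to\R^2$ we define the {\bf fluctuation field}
\[
z(f)=\ell^{-d/2}Z(f),\qquad Z(f)=\sum_x\big(f_1(x/\ell)q_x+f_2(x/\ell)p_x\big).
\]
We also put
\[
b=\ell^{d/2-1/4},\qquad\cE=\frac{\ell^2}sH,\qquad\cM=\cN+b,\qquad\cB=\cE+\cM,\qquad\|\phi\|_\cB=\|\cB^{1/2}\phi\|.
\]
Constants never depend on $\ell$, and $o(1)$ refers to $\ell\to\infty$. We write $\langle\,\cdot\,\rangle$ for $\langle\phi,\,\cdot\,\phi\rangle$, and we use without mention the Sobolev bound $\sum_x|g(x/\ell)|^2\leq C\ell^d\|g\|_{H^d}^2$.

\subsection{An unstable standing wave}

A solution of $\Delta\theta+\sin\theta=0$ on $\R^d$ describes a classical spin configuration with polar angle $\theta$ which precesses uniformly about the third axis. Its linearized dynamics on $L^2(\R^d;\R^2)$ is $U(t)=e^{t\cA}$, where
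\[
\cA f=\big(-(L+w)f_2,\;(L-w)f_1\big),\qquad w=\tfrac12|\nabla\theta|^2,\qquad L=-\Delta-\cos\theta-w .
\]
With $\sT f=(f_1,-f_2)$ we have $U(-t)=\sT U(t)\sT$. We shall use the forms
\[
\sigma(f,g)=\int(f_1g_2-f_2g_1),\qquad\kr fg=\sigma(f,\sT g)=-\int(f_1g_2+f_2g_1).
\]

\begin{proposition}\label{pr:wave}(Linear instability)
There is a smooth radial solution $\theta\neq0$ which, with all its derivatives, is $O(|\xi|^{-(d-1)/2})$, and for which the following holds in every space $H^{2k}$.
\begin{enumerate}
\item[(i)] For every $\varepsilon_0>0$ there is an invariant splitting $E_+\oplus E_0\oplus E_-$. The spaces $E_\pm$ are finite dimensional and consist of Schwartz functions. The group $U(\mp t)$ is bounded on $E_\pm$ for $t\geq0$, and $\|U(t)|_{E_0}\|\leq Ce^{\varepsilon_0|t|}$.
\item[(ii)] There are $\mu>1$ and real Schwartz functions $v^1,\dots,v^n$, $n\geq1$, with $\kr{v^i}{v^j}=\delta_{ij}$, such that, in operator norm,
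\[
\lim_{t\to+\infty}e^{-\mu t}U(t)=\Pi:=\sum_j\kr{v^j}{\,\cdot\,}\,v^j .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
{\it The profile.} Let $\theta(\rho)$ be the regular radial solution with $\theta(0)=\theta_0\in(0,\pi)$. The energy $e=\frac12\theta'^2+1-\cos\theta$ satisfies $e'=-(d-1)\theta'^2/\rho$. Hence $|\theta|\leq\theta_0$ and $\sup w<2$. The function $\tilde e=e+\frac{d-1}{2\rho}\theta\theta'=e\,(1+O(1/\rho))$ satisfies
\[
\tilde e'=-\frac{d-1}{2\rho}\big(\theta'^2+\theta\sin\theta\big)+O(e/\rho^2).
\]
The bracket is at least $ce$ for some $c>0$, so $e$ decays like a power. The bracket also equals $2e(1+O(e))$, and therefore $e=O(\rho^{1-d})$. Higher derivatives are estimated with the equation.

Let $\rho_0$ be the first radius at which $\theta=\pi/2$, and let $\theta_0\uparrow\pi$. By continuous dependence, $\rho_0\to\infty$ and $e(R)\to2$ for every fixed $R$. On $[R,\rho_0]$ the function $\theta$ decreases and $|\theta'|\leq2$, so the energy lost there is at most $2\pi(d-1)/R$. Thus $e(\rho_0)\to2$. After a translation, $\theta$ converges in $C^1_{\rm loc}(\R^d)$ to the planar separatrix, for which
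\[
w=2\sech^2\xi_1,\qquad L=-\Delta+1-4\sech^2\xi_1 .
\]

{\it An eigenvalue larger than one.} We argue as in \cite{RT}. In the variables $a=(f_1+f_2)/\sqrt2$ and $c=(f_1-f_2)/\sqrt2$,
\[
\cA(a,c)=(-wa+Lc,\,-La+wc),\qquad\kr ff=\|c\|^2-\|a\|^2 .
\]
For $\lambda>0$ consider the closed form $\mathsf q_\lambda(c)=\int(\lambda+w)^{-1}(Lc)^2+(\lambda-w)c^2$ on $H^2$. Let $\varsigma>\frac32$ solve $\varsigma(\varsigma+1)=4$. For the separatrix, $L$ annihilates $\sech^\varsigma(\xi_1)\cos(\sqrt{\varsigma^2-1}\,\xi_2)$. If $c$ is this function cut off smoothly at a scale tending to infinity, then
\[
\frac{\mathsf q_{3/2}(c)}{\|c\|^2}\to\frac32-2\,\frac{\int\sech^{2\varsigma+2}}{\int\sech^{2\varsigma}}=\frac32-\frac{4\varsigma}{2\varsigma+1}<0 .
\]
Hence $\mathsf q_{3/2}$ takes a negative value also for the radial solution, if $\theta_0$ is close to $\pi$. Fix such a $\theta_0$.

The form $\mathsf q_2$ is strictly positive, and the bottom of the spectrum of $\mathsf q_\lambda$ is continuous in $\lambda$. It therefore vanishes at some $\lambda\in(\frac32,2)$. Since $w\to0$ at infinity, the essential spectrum of $\mathsf q_\lambda$ lies in $[\lambda,\infty)$. So there is a null vector $c$, and $((\lambda+w)^{-1}Lc,c)$ is an eigenvector of $\cA$ with eigenvalue $\lambda$.

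{\it The splitting.} Write $\cA=\cA_0+\mathsf v$, where $\cA_0$ corresponds to $\theta=0$ and generates a unitary Schr\"odinger group $U_0$. The matrix $\mathsf v$ and its derivatives are $O(|\xi|^{-1})$. The local smoothing estimate \cite{CS} states that $\int_0^t\|\chi|\nabla|^{1/2}U_0(\tau)f\|^2d\tau\leq C\|f\|^2$ for $\chi\in C_c^\infty$. It makes $f\mapsto\mathsf vU_0(\cdot)f$ compact from $L^2$ to $L^2([0,t];L^2)$. By Duhamel's formula $U(t)-U_0(t)$ is compact, so the essential growth bound vanishes in both time directions.

By \cite[Theorem V.3.1]{EN}, the spectrum in $|\mathrm{Re}\,\lambda|\geq\varepsilon_0$ then consists of finitely many eigenvalues of finite multiplicity, and the growth on the complementary spectral subspace is at most $Ce^{\varepsilon_0|t|}$. For $\mathrm{Re}\,\lambda\neq0$ the multiplier $(\lambda-\cA_0)^{-1}$ gains two derivatives and preserves polynomial weights, while $\mathsf v$ gains one power of decay. Iterating, the generalized eigenfunctions are Schwartz functions. This proves (i) in $L^2$.

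If $\cA f=\lambda f$ with $\mathrm{Re}\,\lambda>1$, then $\mathrm{Re}\,\lambda\,\|f\|^2=\langle c,wc\rangle-\langle a,wa\rangle\leq2\|c\|^2$, whence $\kr ff>0$. Now $\cA$ is symmetric for the sesquilinear extension of $\kr\cdot\cdot$. An eigenvector with a non-real eigenvalue, or in the range of $\cA-\lambda$, would thus have $\kr ff=0$. So the eigenvalue $\mu$ of largest real part is real and semisimple, and the form is positive definite on its eigenspace. This proves (ii) in $L^2$. Finally, the norm of $H^{2k}$ is equivalent to the graph norm of $\cA^k$.
\end{proof}

Commuting with the coordinates shows that $U(t)$ preserves the Schwartz space.

\subsection{The generator in the frame of the wave}

Let $\chi\in C_c^\infty$ be equal to $1$ on the unit ball. Put $\theta_\ell(\xi)=\chi(\xi/\ell)\theta(\xi)$, $\theta_x=\theta_\ell(x/\ell)$ and $\cR=\prod_xe^{-i\theta_xS_x^2}$. Then $\cR^*S^3_x\cR=\cos\theta_x\,S^3_x-\sin\theta_x\,S^1_x$. Up to a constant, $\cR^*(\cE-\cN)\cR$ equals
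\begin{align}\label{eq:K}
K=\cE&-\sum_x\big(\cos\theta_x\,n_x+\sqrt s\,F_xq_x\big)\notag\\
&+\sum_{\langle x,y\rangle}\Big[w_{xy}\big(q_xq_y-n_x-n_y+\tfrac1sn_xn_y\big)+c_{xy}(q_xn_y-n_xq_y)\Big],
\end{align}
where $\cE=\ell^2\sum_{\langle x,y\rangle}(n_x+n_y-q_xq_y-p_xp_y-\frac1sn_xn_y)$ and
\[
w_{xy}=\ell^2\big(1-\cos(\theta_y-\theta_x)\big),\qquad c_{xy}=\frac{\ell^2}{\sqrt s}\sin(\theta_y-\theta_x),\qquad F_x=\ell^2\sum_{y\sim x}\sin(\theta_y-\theta_x)+\sin\theta_x .
\]
The term $w_{xy}q_xq_y$ is the extended quadratic perturbation which creates pairs.

We regard the coefficients as functions of $\xi=x/\ell$. Then $w_{xy}$ and $c_{xy}/\ell$ are bounded with all derivatives and tend to zero as $|\xi|\to\infty$, uniformly in $\ell$. The $H^k$ norms of $w_{xy}$ are $O(\log\ell)$. Those of $F$ are $O(\ell^{-1/2})$: by the equation for $\theta$, the cutoff contributes $O(\ell^{-1/2})$ and the discretization $O(\ell^{-3/2})$.

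From \eqref{eq:ccr} we obtain
\begin{equation}\label{eq:lin}
i[K,Z(f)]=Z(\cA_\ell f)+R,\qquad\|(\cA_\ell-\cA)f\|_{H^k}\leq C_k\ell^{-1/2}\|f\|_{H^{k+4}},
\end{equation}
where $R\Omega$ has no one-particle component. Indeed, the linear terms of $i[K,q_x]$ and $i[K,p_x]$ are, respectively,
\[
\ell^2\sum_{y\sim x}(p_x-p_y)-\Big(\cos\theta_x+\sum_{y\sim x}w_{xy}\Big)p_x,\qquad
\sum_{y\sim x}(\ell^2-w_{xy})(q_y-q_x)+\cos\theta_x\,q_x ,
\]
and $\sum_{y\sim x}w_{xy}=2w(x/\ell)+O(\ell^{-1/2})$. Every other term is a scalar, or contains a factor $n$, or is a product of two linear factors at different positions.

\section{Removal of the short distance fluctuations}

In this section times lie in $[-T_*,T_*]$ with $T_*=\frac d2\log\ell$, and
\[
\eta=\ell^{-1/(2d)},\qquad r=(\eta\ell)^{1/2}.
\]

\subsection{Slowly varying interactions}

A {\bf monomial} is a product of operators $a_u$, $a_u^*$ or $n_u$, one for each site $u$ of a finite non-empty set. Every local operator $\Phi$ is uniquely a combination of the identity and of monomials. Those which contain only factors $a^*$ form its {\bf creation part} $\Phi^+$, and those which contain only factors $a$ form its annihilation part. The remaining ones form its {\bf mixed part} $\Phi^\circ$. Note that $\Phi^+\Omega=\Phi\Omega-\langle\Omega,\Phi\Omega\rangle\Omega$. We denote by $\Phi^{+,k}$ the part of $\Phi^+$ of degree $k$.

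A {\bf gradient term} is a product $\ell\,\Gamma\,\mathsf m$. Here $\Gamma$ acts on a bond $e$ and satisfies $\|\Gamma\|\leq1$ and $(1-Q_e)\Gamma(1-Q_e)=0$, while $\mathsf m$ is $1$ or a monomial supported outside $e$. For example, $\Gamma$ can be any contraction which is odd under the transposition.

An {\bf interaction} is a sum
\[
\Phi(t)=\sum_j\sum_{x\in\Z^d}g_j(t,x/\ell)\,\mathsf m_j^x,
\]
invariant under permutations of sites with the same position, where $\mathsf m_j^x$ is the translate by $x$ of a monomial or of a gradient term $\mathsf m_j$. The number of sites in each term is bounded independently of $\ell$, but no bound is imposed on their distance. We say that the coefficients have {\bf size} $\epsilon$ if, for every $k$,
\[
\sum_j\,\sup_t\sum_{i\leq k}\|\partial_t^ig_j(t)\|_{H^k}\leq C_k\,\epsilon .
\]
We then write $\Phi\in\bG(\epsilon)$. We write $\Phi\in\bB(\epsilon)$ if all gradient terms have $\mathsf m=1$, and $\Phi\in\bO(\epsilon)$ if there are none. A subscript $\infty$ means that $H^k$ is replaced by $W^{k,\infty}$, which gives a larger class. Thus
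\[
\bO(\epsilon)\subset\bB(\epsilon)\subset\bG(\epsilon)\subset\bO(\ell\epsilon).
\]
Interactions have zero expectation in $\Omega$, and identities between them are understood modulo scalars. By \eqref{eq:K},
\[
K-\cE\in\bB_\infty(1),\qquad K^+=K^{+,1}+K^{+,2},\qquad K^{+,1}\in\bO(\ell^{-1/2}),\qquad K^{+,2}\in\bO(\log\ell).
\]
The following rules hold, where $f$ has size $\epsilon$:
\begin{gather}
[\bO(\epsilon),\bO_\infty(\epsilon')]\subset\bO(\epsilon\epsilon'),\qquad[\cE,\bO(\epsilon)]\subset\bG(\ell\epsilon),\label{eq:r1}\\
[\cE,Z(f)]\in\bB(\epsilon),\qquad[\bB_\infty(\epsilon'),Z(f)]\subset\bB(\epsilon\epsilon'),\qquad\bB(\epsilon)^+\subset\bO(\epsilon).\label{eq:r2}
\end{gather}
For the first rule, only a bounded number of translates of one monomial overlap another, and Sobolev norms are translation invariant. The second holds because $(1-Q_e)[Q_e,\,\cdot\,](1-Q_e)=0$. On a bond, $Z(f)$ is the sum of a part which commutes with $Q_e$ and of a part of size $\epsilon/\ell$, and this gives the next two rules. For the last one, $\Gamma^+$ is a multiple of $a_u^*-a_v^*$. After an average over the layers and a summation by parts, the factor $\ell$ is absorbed in a difference quotient.

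Let $a_X^*=\prod_{u\in X}a_u^*$. Since $\cE$ generates the stirring process,
\[
e^{-\tau\cE}a_X^*\Omega=\sum_{X'}p_\tau(X,X')\,a_{X'}^*\Omega,
\]
where $p_\tau$ is the transition probability of a symmetric exclusion process. For a creation interaction $\Phi$ with all degrees at least two, we define creation interactions $\sP\Phi$ and $\sI\Phi$ by
\[
(\sP\Phi)\Omega=e^{-\eta\cE/\ell}\Phi\Omega,\qquad(\sI\Phi)\Omega=\int_0^{\eta/\ell}e^{-\tau\cE}\Phi\Omega\,d\tau .
\]
Thus $\sP$ spreads every particle over the distance $r$. As $p_\tau$ is stochastic and translation invariant, $\Phi\in\bO(\epsilon)$ implies $\sP\Phi\in\bO(\epsilon)$ and $\sI\Phi\in\bO(\eta\epsilon/\ell)$.

We call a self-adjoint $\Phi\in\bG(\epsilon)$ {\bf regular} of size $\epsilon$ if $\Phi^+\in\sP\bO(\epsilon)+\bO(\ell^{-d})$. By Propositions \ref{pr:A1} and \ref{pr:A2}, such an interaction satisfies
\begin{equation}\label{eq:regular}
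|\langle\phi',\Phi\phi\rangle|\leq C(\epsilon+\ell^{-d/2})\,\|\phi'\|_\cB\|\phi\|_\cB .
\end{equation}

Apart from $\cE$ and $\cN$, all the interactions below have coefficients which decrease rapidly in $\xi$ and in the distance of $\mathsf m_j$ from the origin. This property is preserved by commutators, by $\sP$, $\sI$ and $U(t)$, and by the splitting of Proposition \ref{pr:wave}. We use it only qualitatively: these interactions are bounded operators, and they and their exponentials preserve $\mathcal D$.

\subsection{The normal form}

A self-adjoint $\tK(t)$ is called {\bf prepared} if
\[
\tK\in K-i[\cE,Y]+\bB(\eta^{1/2})\qquad\text{for some }Y=Y^*\in\bO(\eta^{1/2}/\ell).
\]
In that case $\tK-\cE\in\bG_\infty(1)\subset\bO_\infty(\ell)$. We write $\sD G=\dot G+i[\tK,G]$.

\begin{proposition}\label{pr:step}(Elementary corrections)
Let $\tK$ be prepared.
\begin{enumerate}
\item[(a)] If $f$ has size $\epsilon$ and $G=Z(f)+i[Y,Z(f)]$, then $\sD G\in\bB(\epsilon)$ and
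\[
(\sD G)^{+,1}\in Z(\dot f+\cA f)^++\bO(\eta^{1/2}\epsilon).
\]
\item[(b)] If $\Phi\in\bO(\epsilon)$ is a creation interaction with all degrees at least two, and $G=-i\sI\Phi+i(\sI\Phi)^*$, then $G\in\bO(\eta\epsilon/\ell)$ and
\[
\sD G\in i[\cE,G]+\bO(\eta\epsilon),\qquad(i[\cE,G])^+=\Phi-\sP\Phi .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Z=Z(f)$. By \eqref{eq:r1} and \eqref{eq:r2},
\[
\sD G\in\dot Z+i[K,Z]+[[\cE,Y],Z]-[\cE,[Y,Z]]+\bB(\eta^{1/2}\epsilon).
\]
By the Jacobi identity the two double commutators add up to $-[Y,[\cE,Z]]\in\bO(\eta^{1/2}\epsilon)$. Now (a) follows from \eqref{eq:r2} and \eqref{eq:lin}. In (b), both $\dot G$ and $[\tK-\cE,G]$ belong to $\bO(\eta\epsilon)$. Since $\cE\Omega=0$, we have $i[\cE,G]\Omega=\cE(\sI\Phi)\Omega=(\Phi-\sP\Phi)\Omega$.
\end{proof}

\begin{proposition}\label{pr:normal}(Normal form)
There are unitaries $\cW(t)$ and a prepared $\tK(t)$ with the following properties.
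\begin{enumerate}
\item[(i)] Up to a scalar, $\cW^*K\cW-i\cW^*\dot\cW$ differs from $\tK$ by an operator of norm $O(\ell^{-1})$.
\item[(ii)] $\tK=K^\circ+\sP K^{+,2}+(\sP K^{+,2})^*+\Psi$, where $\Psi$ is regular of size $\eta^{1/2}$.
\item[(iii)] For every local $A$, $\|\cW^*A\cW-A\|\leq C\eta^{1/2}\|A\|$, where $C$ depends only on the number of sites in the support of $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from $\cW=1$, $\tK=K$ and $Y=0$. Replacing $\cW$ by $\cW e^{-iG}$ replaces $\tK$ by
\[
\tK-\int_0^1e^{i\tau G}(\sD G)e^{-i\tau G}d\tau .
\]
All the generators $G$ will belong to $\bO(\eta^{1/2})$. By the Cauchy--Schwarz inequality, the commutator of an element of $\bO(\epsilon)$ with one of $\bO(\epsilon')$ has operator norm at most $C\ell^d\epsilon\epsilon'$. We may therefore stop the commutator expansion of the integral at an order which depends only on $d$, with a remainder of norm $O(\ell^{-1})$. We leave this remainder out of $\tK$. Later steps only conjugate it by unitaries.

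By \eqref{eq:r1} and \eqref{eq:r2}, the two kinds of generators have the following effect:
\begin{align*}
\text{(a)}\quad&\tK_{\rm new}\in\tK-\sD G+\bB(\epsilon^2)&&\text{if }\epsilon\leq\eta^{1/2},\\
\text{(b)}\quad&\tK_{\rm new}\in\tK-i[\cE,G]+\bO(\eta\epsilon)&&\text{if }\epsilon\leq\log\ell .
\end{align*}
In both cases $\tK_{\rm new}$ is prepared, with the same $Y$ in (a) and with $Y+G$ in (b).

First apply (b) to $\Phi=K^{+,2}$. Afterwards
\begin{equation}\label{eq:ind}
\tK^+\in\sP K^{+,2}+\sP\bO(\eta^{1/2})+\Sigma,\qquad\Sigma\in\bO(\epsilon),
\end{equation}
with $\epsilon=\eta^{3/4}$. Suppose that \eqref{eq:ind} holds for some $\epsilon\leq\eta^{3/4}$. Then $\Sigma^{+,1}=Z(g)^+$ for an $\R^2$-valued $g$ of size $\epsilon$. We solve $\dot f+\cA f=g$ by
\[
f(t)=\int_{t_0}^tU(\tau-t)g(\tau)\,d\tau,
\]
with $t_0=0$ for the component in $E_0$ and $t_0=\mp T_*$ for the component in $E_\pm$. Taking $\varepsilon_0=1/(8d^2)$ in Proposition \ref{pr:wave}, we have $T_*e^{\varepsilon_0T_*}\leq C\eta^{-1/4}$. So $f$ has size $\eta^{-1/4}\epsilon\leq\eta^{1/2}$, its time derivatives being estimated with the equation.

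Apply (a) with this $f$. The part of $\Sigma$ of degree one now has size $\eta^{1/4}\epsilon$, and the rest has size $\eta^{-1/4}\epsilon$. Apply (b) to this rest. We recover \eqref{eq:ind} with $\eta^{1/4}\epsilon$ in place of $\epsilon$. After $8d^2$ rounds, $\Sigma\in\bO(\ell^{-d})$.

Moreover $\tK-K\in\bG(\eta^{1/2})$, and the mixed part of a gradient term is a combination of gradient terms, see the proof of Proposition \ref{pr:A1}. This gives (i) and (ii). Property (iii) follows from $\|[G,A]\|\leq C\eta^{1/2}\|A\|$.
\end{proof}

From now on $\tK$ is the operator just constructed. The fluctuation fields have to be corrected to the same order.

\begin{proposition}\label{pr:fields}(Corrected fields)
Let $f$ be a Schwartz function and $|t|\leq T_*$. For $\tau$ between $0$ and $t$ there is a self-adjoint interaction
\[
\cZ(\tau)\in Z\big(U(t-\tau)f\big)+e^{\mu|t-\tau|}\,\bO(\eta^{1/4})
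\]
such that the operator $\sD\cZ$, with its scalar part included, satisfies
\begin{equation}\label{eq:DZ}
|\langle\phi',(\sD\cZ)(\tau)\phi\rangle|\leq Ce^{\mu|t-\tau|}\,\|\phi'\|_\cB\|\phi\|_\cB .
\end{equation}
The constants are uniform in $t$, and in $f$ when $f$ ranges over a set bounded in every $H^k$.
\end{proposition}

\begin{proof}
In this proof, sizes are measured after division by $e^{\mu|t-\tau|}$. By Proposition \ref{pr:wave}, $U(t-\tau)f$ has size $1$. Let $\cZ$ be the corresponding generator of type (a). Then $\sD\cZ\in\bB(1)$, and its creation part of degree one has size $\eta^{1/2}$. Subtract from $\cZ$ the generator of type (b) associated with the creation part of higher degree. We obtain
\[
(\sD\cZ)^+\in\sP\bO(1)+\bO(\epsilon)
\]
with $\epsilon=\eta^{1/2}$. We now repeat the rounds of the previous proof, subtracting the generators from $\cZ$. This time the equation of degree one is solved with zero data at time $t$, which costs a factor $CT_*\leq C\eta^{-1/4}$. Each round reduces $\epsilon$ by $\eta^{1/4}$. In the end $\sD\cZ$ is regular of size $1$ modulo scalars, and the part of $\cZ^+$ of degree at least two lies in $\bO(\eta^{1/2}/\ell)$.

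In view of \eqref{eq:regular}, only the scalar part remains to be estimated. It is at most $2|\langle\tK\Omega,\cZ\Omega\rangle|$. By \eqref{eq:ind}, \eqref{eq:A1} and \eqref{eq:overlap}, this is bounded by
\[
C\ell^dr^{-d}\,\frac{\eta^{1/2}}\ell\,\log\ell+C\leq Cb .
\]
Since $\cB\geq b$, we obtain \eqref{eq:DZ}.
\end{proof}

\section{Growth of the fluctuations}

We measure the distance from the wave by the {\bf modulated energy} $\cG(t)=\tK(t)+C_0\cM$, where $C_0$ is a large constant.

Fix an even $\rho\in C_c^\infty$, $\rho\geq0$, supported in the unit ball and of integral one. For $0<\kappa\leq1$ and $x\in\Z^d$, let $P^x$ be the probability vector on $\Z^d$ with $P^x_y$ proportional to $\rho((y-x)/(\kappa\ell))$. Let $f^{x,1},f^{x,2}$ be the multiples of $\rho((\,\cdot-x/\ell)/\kappa)$, in the first and in the second component, for which
\[
q(P^x):=\sum_yP_y^xq_y=\ell^{-d/2}z(f^{x,1}),\qquad p(P^x)=\ell^{-d/2}z(f^{x,2}).
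\]
These functions have integral $1+o(1)$. For fixed $\kappa$ they form a set which is bounded in every $H^k$.

\begin{proposition}\label{pr:energy}(Energy inequalities)
There are $C_0$ and $\kappa$ such that, for large $\ell$,
\begin{gather}
\tfrac12\cB\leq\cG\leq C\cB,\qquad\mathrm{Re}\,\langle\cM^2\phi,\cG\phi\rangle\geq0,\qquad\|\cM\phi\|^2+|\langle[\tK,\cM^2]\rangle|\leq C\|\cG\phi\|^2,\label{eq:e1}\\
|\langle\sD\cG\rangle|\leq\frac\mu4\langle\cG\rangle+C\Big(b\|\phi\|^2+\sup_{x,i}\|z(f^{x,i})\phi\|^2+\ell^{-d}\|\cG\phi\|^2\Big).\label{eq:e2}
\end{gather}
\end{proposition}

\begin{proof}
Write $\tK-\cE=\sum_jK_j$ with $[\cN,K_j]=jK_j$. The range of $j$ is bounded independently of $\ell$. Proposition \ref{pr:normal}(ii) and Propositions \ref{pr:A1} and \ref{pr:A2} apply to each component and give
\[
|\langle\phi',K_j\phi\rangle|\leq C\big(\|\cM^{1/2}\phi'\|\,\|\phi\|_\cB+\|\phi'\|_\cB\|\cM^{1/2}\phi\|\big).
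\]
Since $\cM^{k/2}K_j=K_j(\cM+j)^{k/2}$, and $\cM$ commutes with $\cE$, it follows that
\[
|\langle\cM^k\phi,K_j\phi\rangle|\leq C\langle\cM^{k+1}\rangle^{1/2}\langle\cM^k\cB\rangle^{1/2},\qquad k=0,1,2 .
\]
For large $C_0$ we thus have $\mathrm{Re}\,\langle\cM^k\phi,\cG\phi\rangle\geq\frac12\langle\cM^k\cB\rangle$. The cases $k=0$ and $k=2$ give the first two claims in \eqref{eq:e1}. The case $k=1$ gives $\|\cM\phi\|^2\leq\langle\cM\cB\rangle\leq4\|\cG\phi\|^2$. The third claim follows, because $[\cM^2,K_j]=j(\cM K_j+K_j\cM)$.

Next, $\sD\cG=\dot\Psi-iC_0\sum_jjK_j$. By \eqref{eq:regular}, the contributions of $\Psi$ and $\dot\Psi$ are $o(1)\langle\cB\rangle$. The other terms which change $\cN$ are the cubic term of \eqref{eq:K} and $\sP K^{+,2}$ with its adjoint. Their weights, in the sense of the appendix, are controlled by $|c_{xy}|/\ell$ and by an average of $w_{xy}$ over the distance $r=o(\ell)$. So for every $\epsilon>0$ there is an $R$ such that, for large $\ell$, these weights are smaller than $\epsilon$ outside the ball of radius $R\ell$. Consequently there is an $R$ for which
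\[
|\langle\sD\cG\rangle|\leq\frac\mu8\langle\cG\rangle+C\Big(b\|\phi\|^2+\sum_{|y|\leq R\ell}\langle n_y\rangle\Big).
\]
We sum \eqref{eq:c2}, with $P=P^x$, over $|x|\leq(R+1)\ell$. Using \eqref{eq:c1} and $P^x_y\leq C(\kappa\ell)^{-d}$, we find
\[
\sum_{|y|\leq R\ell}\langle n_y\rangle\leq C_R\sup_{x,i}\|z(f^{x,i})\phi\|^2+C(\kappa\ell)^{-d}\|\cN\phi\|^2+C\kappa^2\langle\cE\rangle .
\]
For small $\kappa$, this and \eqref{eq:e1} prove \eqref{eq:e2}.
\end{proof}

For $0<\delta<1$ we define the amplification time $T\leq T_*$ and a threshold $\nu$ by
\[
e^{\mu T}=\delta\ell^{d/2},\qquad\nu(t)=\ell^{d/2}e^{\mu|t|}.
\]
Let $\cV(t)$ be the unitary propagator of $\tK(t)$. The {\bf damped evolution} is defined by
\[
\dot V(t)=\big(-i\tK(t)\mp\cG(t)/\nu(t)\big)V(t)\quad\text{for }\pm t\geq0,\qquad V(0)=1 .
\]
Both are given by Dyson series, since $\tK-\cE+\cN$ is bounded. They preserve $\mathcal D$, and $V(t)$ is a contraction. We fix $C_1\geq1$ and call a unit vector $\psi$ {\bf admissible} if $\langle\psi,(\cE+\cN)\psi\rangle\leq C_1$.

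\begin{proposition}\label{pr:growth}(Amplification)
Let $\delta$ be small and let $\ell$ be large, depending on $\delta$. Then, for every admissible $\psi$ and for $V=V(\pm T)$,
\begin{gather}
\|V\psi-\cV(\pm T)\psi\|\leq C\delta^{1/2},\qquad\langle V\psi,\cE V\psi\rangle\leq C\delta^2\ell^d,\qquad\|\cN V\psi\|\leq C\delta^{3/2}\ell^d,\label{eq:g1}\\
\|z(f)V\psi-Vz\big(U(\pm T)f\big)\psi\|\leq C_f\,\delta^{1/2}e^{\mu T}.\label{eq:g2}
\end{gather}
The constants do not depend on $\delta$, and $C_f$ is uniform on sets bounded in every $H^k$.
\end{proposition}

\begin{proof}
The two time directions are treated in the same way, so we take $t\geq0$. Put
\[
\phi_t=V(t)\psi,\qquad u(t)=\langle\phi_t,\cG\phi_t\rangle,\qquad m(t)=e^{2\mu t}+be^{\mu t/2},\qquad\bar u=1+\sup_{[0,T]}u/m .
\]
We have $\dot u=\langle\sD\cG\rangle-2\nu^{-1}\|\cG\phi_t\|^2$ and $\nu\leq\delta\ell^d$. For small $\delta$, \eqref{eq:e2} thus gives
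\begin{equation}\label{eq:gron}
\dot u+\nu^{-1}\|\cG\phi_t\|^2\leq\frac\mu4u+Cb+C\sup_{x,i}\|z(f^{x,i})\phi_t\|^2 .
\end{equation}

Let $\cZ$ be the corrected field associated with $f$ and $t$, and let $\zeta_\tau=\cZ(\tau)\phi_\tau-V(\tau)\cZ(0)\psi$. Then $\zeta_0=0$ and
\[
\dot\zeta=(-i\tK-\cG/\nu)\zeta+\varrho,\qquad\varrho=\big(\sD\cZ+\nu^{-1}[\cG,\cZ]\big)\phi_\tau .
\]
Hence
\[
\frac d{d\tau}\|\zeta\|^2=-\frac2\nu\|\cG^{1/2}\zeta\|^2+2\,\mathrm{Re}\,\langle\zeta,\varrho\rangle\leq\frac\nu2\|\cG^{-1/2}\varrho\|^2 .
\]
We have $[\cG,\cZ]=-i\sD\cZ+i\dot\cZ+C_0[\cN,\cZ]$, and the last two terms lie in $e^{\mu(t-\tau)}\bO(1)$. By \eqref{eq:DZ} and the adjoint of \eqref{eq:A1},
\[
\|\cG^{-1/2}\varrho\|^2\leq Ce^{2\mu(t-\tau)}\big(u(\tau)+\ell^d\nu(\tau)^{-2}\big).
\]
Inserting $u\leq\bar um$ and integrating, we get
\[
\ell^{-d}\|\zeta_t\|^2\leq Ce^{2\mu t}\,\bar u\,\big(\ell^{-d/2}e^{\mu T}+b\,\ell^{-d/2}\big)=Ce^{2\mu t}\,\bar u\,(\delta+\ell^{-1/4}).
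\]
By \eqref{eq:A1}, replacing $\cZ$ by the uncorrected fields at the times $0$ and $t$ adds at most $C\eta^{1/2}(u(t)+e^{2\mu t})$. For large $\ell$ we conclude that
\begin{equation}\label{eq:duh}
\|z(f)\phi_t-V(t)z\big(U(t)f\big)\psi\|^2\leq C_f\,\delta\,\bar u\,m(t).
\end{equation}

Since $\|z(U(t)f)\psi\|\leq C_fe^{\mu t}$, the last term of \eqref{eq:gron} is at most $C(1+\delta\bar u)m(t)$. Also $u(0)\leq Cb$. Gronwall's inequality gives $\bar u\leq C(1+\delta\bar u)$, and so $\bar u\leq C$ for small $\delta$. For large $\ell$ we have $m(T)\leq2e^{2\mu T}=2\delta^2\ell^d$. This proves \eqref{eq:g2} and the second bound in \eqref{eq:g1}.

Integrating \eqref{eq:gron} over an interval $I$ of length at most one which ends at $t$, we obtain
\begin{equation}\label{eq:diss}
\int_I\nu^{-1}\|\cG\phi_\tau\|^2d\tau\leq Cm(t).
\end{equation}
By Duhamel's formula and the Cauchy--Schwarz inequality,
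\[
\|\phi_T-\cV(T)\psi\|\leq\int_0^T\nu^{-1}\|\cG\phi_\tau\|\,d\tau\leq C\sum_{0\leq k\leq T+1}\Big(\frac{m(k)}{\nu(k)}\Big)^{1/2}\leq C\big(\delta^{1/2}+\ell^{-1/8}\big).
\]
Finally, \eqref{eq:e1} gives $\frac d{d\tau}\|\cM\phi_\tau\|^2\leq C\|\cG\phi_\tau\|^2$ and $\|\cM\phi_\tau\|^2\leq C\|\cG\phi_\tau\|^2$. We integrate the first inequality from $\tau$ to $T$ and average over $\tau\in[T-1,T]$. With \eqref{eq:diss} this yields $\|\cM\phi_T\|^2\leq C\nu(T)m(T)\leq C\delta^3\ell^{2d}$.
\end{proof}

\section{Failure of asymptotic abelianness}

\begin{theorem}\label{th:main}(Maximal non-commutativity)
Let $d\geq2$ and $s\in\{\frac12,1,\frac32,\dots\}$. For every $\varepsilon>0$ there are a finite cube $\Lambda$ and $\gamma\in\R$ for which \eqref{eq:main} holds. In particular, the Heisenberg dynamics on $\Z^d$ is not asymptotically abelian.
\end{theorem}

\begin{proof}
{\it Two anticommuting Weyl operators.} Since $\kr{v^1}{v^1}=1$, the second component $v_2^1$ does not vanish identically. The zeros of $\sin\theta$ form a locally finite union of spheres. We can thus choose $\xi_0\in\R^d$ and $\lambda>0$ such that
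\[
h_+=\lambda\sqrt s\,\sin\theta(\xi_0)\sum_jv_2^j(\xi_0)\,v^j,\qquad h_-=\sT h_+
\]
satisfy $\sigma(h_+,h_-)=\kr{h_+}{h_+}=\pi$. Let $W_\pm=e^{iz(h_\pm)}$. These operators are products over the positions. Expanding each factor to second order with \eqref{eq:ccr}, and summing the third order errors to $O(\ell^{-d/2})$, we find
\begin{equation}\label{eq:weyl}
\langle W_-W_+\Omega,W_+W_-\Omega\rangle\to e^{-i\sigma(h_+,h_-)}=-1 .
\end{equation}

For unit vectors, \eqref{eq:A1} gives $|\langle[\cN,z(h_\pm)]\rangle|\leq C\langle\cN+1\rangle^{1/2}$. The commutator $[\cE,Z(h_\pm)]$ is a sum of gradient terms $\ell\Gamma$ with coefficients of size one, and $|\langle\Gamma\rangle|\leq2\|Q_e\phi\|$. Hence $|\langle[\cE,z(h_\pm)]\rangle|\leq C\langle\cE\rangle^{1/2}$. By Gronwall's inequality, the vectors
\[
e^{i\tau z(h_\pm)}\Omega,\qquad e^{i\tau z(h_\pm)}W_\mp\Omega,\qquad0\leq\tau\leq1,
\]
are admissible for a suitable $C_1$, which we now fix.

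{\it Reading the fluctuation from a block.} We introduce small parameters $\kappa\leq\kappa'$ and $\delta$, and a cube $\Lambda$. The number $\kappa$ which defines $P^x$ here is unrelated to the one fixed in Proposition \ref{pr:energy}. Put $\gamma=\lambda/(\delta|\Lambda|)$, and let $A_x$ be the translate of $A$ by $x$. We consider the points $x$ of
\[
\Xi=\{x\in\Z^d:|x/\ell-\xi_0|\leq\kappa'\}.
\]
Let $\bar P^x$ be the uniform probability on $x+\Lambda$. Up to a phase and an error $o(1)$ in norm, $\cR^*A_x\cR$ equals $e^{iD_x}$, where
\[
D_x=-\frac\lambda\delta\Big(\cos\theta_x\;n(\bar P^x)+\sqrt s\,\sin\theta_x\;q(\bar P^x)\Big).
\]

Let $\psi$ be admissible and $V=V(\pm T)$. We transform $D_xV\psi$ in three steps.

First we replace $\bar P^x$ by $P^x$. By \eqref{eq:c3}, \eqref{eq:c1} and \eqref{eq:g1}, the mean over $x\in\Xi$ of the squared error is at most
\[
C\delta^{-2}\Big(|\Lambda|^{-1}+o(1)+\frac{\kappa^2}{|\Xi|}\langle V\psi,\cE V\psi\rangle\Big)\leq C\big(\delta^{-2}|\Lambda|^{-1}+\kappa^2\kappa'^{-d}\big)+o(1).
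\]
Next we drop the term containing $n(P^x)$. By \eqref{eq:g1}, its norm is at most $C\delta^{-1}(\kappa\ell)^{-d}\|\cN V\psi\|\leq C_\kappa\delta^{1/2}$.

What is left is $-\lambda\sqrt s\sin\theta_x\,e^{-\mu T}z(f^{x,1})V\psi$, to which we apply \eqref{eq:g2}. We have $\sT f^{x,1}=f^{x,1}$. By Proposition \ref{pr:wave}(ii),
\[
\big\|-\lambda\sqrt s\,\sin\theta_x\,e^{-\mu T}U(\pm T)f^{x,1}-h_\pm\big\|_{H^{2d}}\leq C\kappa'+o(1).
\]

Collecting these bounds, the mean over $x\in\Xi$ of $\|(D_xV-Vz(h_\pm))\psi\|$ is at most
\[
\Delta:=C\big(\kappa'+\kappa\kappa'^{-d/2}+\delta^{-1}|\Lambda|^{-1/2}\big)+C_\kappa\delta^{1/2}+o(1).
\]
We can make $\Delta$ as small as we wish by choosing, in this order, $\kappa'$, $\kappa$, $\delta$, $\Lambda$ and $\ell$. In particular, $\Lambda$ and $\gamma$ do not depend on $\ell$.

{\it The commutator.} Differentiating $e^{-i\tau D_x}Ve^{i\tau z(h_\pm)}\psi$ in $\tau$ gives
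\[
\|e^{iD_x}V\psi-VW_\pm\psi\|\leq\int_0^1\big\|\big(D_xV-Vz(h_\pm)\big)e^{i\tau z(h_\pm)}\psi\big\|\,d\tau .
\]
We use this for $\psi=\Omega$ and $\psi=W_\mp\Omega$. The vectors $e^{i\tau z(h_\pm)}\psi$ are admissible and do not depend on $x$. So there is one $x\in\Xi$ for which the four integrals are all at most $4\Delta$. By \eqref{eq:g1} we may replace $V$ by $\cV(\pm T)$. The unitaries $A_\pm=\cV(\pm T)^*e^{iD_x}\cV(\pm T)$ therefore satisfy
\[
\|(A_\pm-W_\pm)\Omega\|+\|(A_\pm-W_\pm)W_\mp\Omega\|\leq C\Delta .
\]
Together with \eqref{eq:weyl}, this gives $\|[A_+,A_-]\Omega\|\geq2-C\Delta-o(1)$.

It remains to return to the original frame. Since $A_x$ commutes with $\cN$,
\[
e^{itK}\cR^*A_x\cR\,e^{-itK}=\cR^*\alpha_{\ell^2t/s}(A_x)\cR .
\]
By Proposition \ref{pr:normal}(i), $e^{-itK}\cW(0)$ equals $\cW(t)\cV(t)$ up to a phase and an error $O(T/\ell)$. With Proposition \ref{pr:normal}(iii) we conclude that, up to a phase and $o(1)$,
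\[
A_\pm=\cW(0)^*\cR^*\,\alpha_{\pm\ell^2T/s}(A_x)\,\cR\,\cW(0).
\]
By invariance under space and time translations,
\[
\|[\alpha_{\pm2\ell^2T/s}(A),A]\|\geq2-\varepsilon
\]
for all large $\ell$. The time $2\ell^2T/s$ is a continuous function of the real parameter $\ell$ and tends to infinity. Hence it takes every large value.
\end{proof}

\noindent{\bf Remark}
For self-adjoint $X$ and $X'$ one has $\|[e^{iX},e^{iX'}]\|\leq\|[X,X']\|$. The theorem thus implies
\[
\liminf_{|t|\to\infty}\ \max_{x\in\Lambda-\Lambda}\|[\alpha_t(S_x^3),S_0^3]\|>0 .
\]
Averaging the norm in time therefore does not restore decay. The dynamics is not $L^1$-asymptotically abelian on any dense subalgebra, since this would imply \eqref{eq:AA}. Because $A$ commutes with $\cN$, the same conclusions hold for the observables invariant under rotations about the third axis, and in any uniform magnetic field along this axis.

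\section{Conclusion and open questions}

We have shown that the Heisenberg dynamics is not asymptotically abelian in norm, for any spin and in any dimension $d\geq2$. Theorems on stability and return to equilibrium which assume \eqref{eq:AA}, or its integrable version, therefore do not apply to this model. As in \cite{DFP}, dispersion is defeated by an extended perturbation, which is here carried by the state.

The states which we used depend on the time and are far from thermal equilibrium. The result does not decide whether a given KMS state is mixing, or whether the commutators tend to zero weakly in its representation. It also leaves open asymptotic abelianness on the subalgebra of $SU(2)$-invariant observables, whose local elements do not detect a slowly varying magnetization. Finally, the proof uses the full rotation symmetry in \eqref{eq:r2}, and so it does not cover the XY model in dimension $d\geq2$.

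\appendix
\section{Some technical propositions}

For a finite set $X$ of sites, let $\pi_X$ be the projection onto the vectors in which some spin of $X$ is down. Then $\pi_X\leq\sum_{u\in X}n_u$. Given an interaction, its {\bf weight} $\omega_u$ is the sum of $|g_j(t,x/\ell)|$ over the terms whose support contains $u$. It is bounded for interactions in $\bG_\infty(1)$. We consider the estimate
\begin{equation}\label{eq:form}
|\langle\phi',\Phi\phi\rangle|\leq C\big(\|\phi'\|_\omega\|\phi\|_\cB+\|\phi'\|_\cB\|\phi\|_\omega\big),\qquad\|\phi\|_\omega^2=\sum_u\omega_u\langle n_u\rangle+b\|\phi\|^2 .
\end{equation}

A creation operator $\Phi=\sum_Xc(X)a_X^*$ of fixed degree satisfies
\begin{equation}\label{eq:creation}
\|\Phi^*\phi\|\leq\sum_X|c(X)|\,\|\pi_X\phi\|,\qquad\|\Phi\phi\|^2\leq\sum_X|c(X)|^2\|\phi\|^2+\Big(\sum_X|c(X)|\,\|\pi_X\phi\|\Big)^2 .
\end{equation}
Indeed, for $X\neq X'$ the product $a_Xa_{X'}^*$ annihilates at a site of $X\setminus X'$ and creates at a site of $X'\setminus X$. Hence $|\langle a_Xa_{X'}^*\rangle|\leq\|\pi_X\phi\|\|\pi_{X'}\phi\|$.

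\begin{proposition}\label{pr:A1}
If $\Phi\in\bO(1)$, then
\begin{equation}\label{eq:A1}
\|\Phi\phi\|\leq C\ell^{d/2}\|(\cN+1)^{1/2}\phi\| .
\end{equation}
If $\Phi\in\bG_\infty(1)$, then $\Phi^\circ$ satisfies \eqref{eq:form}.
\end{proposition}

\begin{proof}
For \eqref{eq:A1} it suffices to consider the translates of one monomial $\mathsf m$, with support $X$. If $\mathsf m$ is a creation monomial, we use \eqref{eq:creation}. Otherwise $\|\mathsf m\phi\|\leq\|\pi_X\phi\|$. In both cases we conclude with the Cauchy--Schwarz inequality.

A mixed monomial satisfies $\mathsf m=\pi_X\mathsf m\,\pi_X$, which gives \eqref{eq:form} for these terms. For a gradient term on $e=\{u,v\}$, write
\[
\Gamma=c\,(a_u^*-a_v^*)+c'(a_u-a_v)+\Gamma^\circ .
\]
Each summand vanishes between triplet states, and the mixed part $N$ of $\Gamma\mathsf m$ is a sum of some of these summands multiplied by $\mathsf m$. So $N=Q_eN+(1-Q_e)NQ_e$. Also $N=\pi_XN\pi_X$, where $X$ is the support of the term, and $\pi_X$ commutes with $Q_e$. Therefore
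\[
|\langle\phi',\ell N\phi\rangle|\leq C\ell\big(\|Q_e\phi'\|\|\pi_X\phi\|+\|\pi_X\phi'\|\|Q_e\phi\|\big).
\]
We sum over the terms, using the Cauchy--Schwarz inequality and $\ell^2\sum_eQ_e=s\cE$.
\end{proof}

\begin{proposition}\label{pr:A2}
Let $\Phi$ be $K^{+,2}$, or a creation interaction in $\bO(1)$ with all degrees at least two. Then $\sP\Phi$ satisfies \eqref{eq:form}. Its weight is the weight of $\Phi$, averaged with the one-particle transition probability. Moreover, for $\Phi'\in\bO(\epsilon)$,
\begin{equation}\label{eq:overlap}
|\langle(\sP\Phi)\Omega,\Phi'\Omega\rangle|\leq C\epsilon\,\ell^dr^{-d}\log\ell .
\end{equation}
\end{proposition}

\begin{proof}
By the triangle inequality we may take $\Phi=\sum_xg_x\,a^*_{X_0+x}$, with $|X_0|=k\geq2$, $|g_x|\leq1$ and $\sum_x|g_x|^2\leq C\ell^d\log^2\ell$. Put $p=p_{\eta/\ell}$. Then $\sP\Phi=\sum_Xc(X)a_X^*$ with $c(X)=\sum_xg_x\,p(X_0+x,X)$. The statement about the weight holds because each stirred particle performs a random walk.

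Liggett's inequality \cite[Proposition VIII.1.7]{Li} implies that, for the symmetric exclusion process started from a fixed configuration, the probability that all the sites of $X$ are occupied is at most the product of the individual probabilities. Each of these is at most $Cr^{-d}$, and its sum over the translates $x$ is at most $k$. Hence
\[
\sum_xp(X_0+x,X)\leq Cr^{-d(k-1)} .
\]
The Schur test gives \eqref{eq:overlap}, as well as
\begin{equation}\label{eq:HS}
\sum_X|c(X)|^2\leq Cr^{-d(k-1)}\ell^d\log^2\ell .
\end{equation}

{\it Degree $k\geq3$.} In this case \eqref{eq:HS} is at most $C\ell^{1/2}\log^2\ell\leq Cb$. Write
\[
\sP\Phi=\frac1k\sum_ua_u^*\Phi_u,\qquad\Phi_u=\sum_{X\ni u}c(X)\,a^*_{X\setminus\{u\}} .
\]
By \eqref{eq:creation}, $\sum_u\|\Phi_u\phi\|^2\leq C\|\phi\|^2_\omega$. Thus $|\langle\phi',\sP\Phi\,\phi\rangle|\leq C\|\cN^{1/2}\phi'\|\|\phi\|_\omega$.

{\it Degree two.} Now $\sP\Phi=\frac12\sum_{u\neq v}c(u,v)a_u^*a_v^*$, and we need the kinetic energy. We move $v$ away from $u$ along the P\'olya urn paths of \cite{LP}. Such a path stays in the layer of $v$ and is monotone in an orthant which opens away from $u$. After $i$ steps, of which $i_j$ were in direction $j$, the next step is in direction $j$ with probability $(i_j+1)/(i+d)$. The position after $i$ steps is then uniform on the corresponding simplex. We stop after a number of steps which is uniform in $[\ell,2\ell]$. Telescoping and averaging,
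\[
a_v^*=\sum_eJ_{uv}(e)\,D_e+\sum_{v'}J'_{uv}(v')\,a_{v'}^*,
\]
where $D_e$ is the difference of $a^*$ along $e$, and no term involves the site $u$. Furthermore
\[
|J_{uv}(e)|\leq\bar J(e-v):=C(1+|e-v|)^{1-d}\,1_{|e-v|\leq C\ell},\qquad0\leq J'_{uv}(v')\leq C\ell^{-d}\,1_{|v'-v|\leq C\ell}.
\]

The first sum contributes $\frac12\sum_eD_e\Phi_e$, where $\Phi_e=\sum_uc'(u,e)a_u^*$ and $c'(u,e)=\sum_vc(u,v)J_{uv}(e)$. The operator $\Phi_e$ acts outside $e$, and $D_e=Q_eD_e+(1-Q_e)D_eQ_e$. So
\[
|\langle\phi',D_e\Phi_e\phi\rangle|\leq C\big(\|Q_e\phi'\|\|\Phi_e\phi\|+\|\Phi_e^*\phi'\|\|Q_e\phi\|\big).
\]
Since $\|\bar J\|_1\leq C\ell$, we have $\sum_e|c'(u,e)|\leq C\ell\,\omega_u$ and $\sum_u|c'(u,e)|\leq C\ell$. We split $\bar J$ at the distance $r$. The inner part has $\ell^1$ norm $O(r)$, and the square of the $\ell^2$ norm of the outer part is $O(r^{2-d}\log\ell)$. Young's inequality, \eqref{eq:HS} and $\sum_u\omega_u^2\leq C\sum_x|g_x|^2$ give
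\[
\sum_{u,e}|c'(u,e)|^2\leq Cr^{2-d}\ell^d\log^3\ell\leq C\ell^2b .
\]
Here we used $(\ell/r)^{d-2}\leq\ell^{d/2-3/4}$. By \eqref{eq:creation},
\[
\sum_e\big(\|\Phi_e\phi\|^2+\|\Phi_e^*\phi\|^2\big)\leq C\ell^2\|\phi\|_\omega^2 .
\]
With $\ell^2\sum_eQ_e=s\cE$, this proves \eqref{eq:form} for the first sum.

The second sum contributes $\frac12\sum_{v'}a_{v'}^*\Phi'_{v'}$, where $\Phi'_{v'}$ has the kernel $\sum_vc(u,v)J'_{uv}(v')$. The sums of its modulus over $v'$ and over $u$ are at most $C\omega_u$ and $C$, respectively. Its square sum is at most $C\ell^{-d}\sum_u\omega_u^2\leq Cb$. We conclude as for degree three.
\end{proof}

For a probability vector $P$ on $\Z^d$ we write $n(P)=\sum_xP_xn_x$, and similarly for the spin operators. Let $\cQ_{xy}$ be the sum of $Q_{uv}$ over the distinct sites $u,v$ with positions $x,y$.

\begin{proposition}\label{pr:A3}
For $y\in\Z^d$ and finitely supported probability vectors $P,P'$,
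\begin{gather}
\sum_x\cQ_{x,x+y}\leq C(1+|y|^2)H,\label{eq:c1}\\
n(P)\leq C\Big(S^-(P)S^+(P)+n(P)^2+\sum_{x,y}P_xP_y\,\cQ_{xy}\Big),\label{eq:c2}\\
\sum_{i=1}^3\big(S^i(P)-S^i(P')\big)^2\leq s\|P-P'\|_2^2+2\sum_{x,y}P_xP'_y\,\cQ_{xy}.\label{eq:c3}
\end{gather}
\end{proposition}

\begin{proof}
The first bound is a path inequality as in \cite{CGS}. The transposition of $u$ and $v$ is a product of transpositions along a path which joins them, each used at most twice. So $\|Q_{uv}\phi\|\leq2\sum_{e\in\text{path}}\|Q_e\phi\|$. We square this and sum over the translates of the path.

For $u\neq v$ we have $Q_{uv}=\frac12(n_u+n_v)-n_un_v-\frac12(a_u^*a_v+a_v^*a_u)$. For a probability vector $\beta$ on the sites it follows that
\[
\sum_u\beta_un_u=\sum_{u,v}\beta_u\beta_v\,a_u^*a_v+\Big(\sum_u\beta_un_u\Big)^2+\sum_{u\neq v}\beta_u\beta_vQ_{uv}-\sum_u\beta_u^2n_u .
\]
Taking $\beta_u=P_x/(2s)$ for $u$ at position $x$ gives \eqref{eq:c2}.

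Finally, let $\beta_u=P_x-P'_x$ for $u$ at position $x$, so that $\sum_u\beta_u=0$. The left hand side of \eqref{eq:c3} equals $\frac12\sum_u\beta_u^2-\sum_{u\neq v}\beta_u\beta_vQ_{uv}$. Since $Q_{uv}\geq0$, the bound follows.
\end{proof}

\begin{thebibliography}{ADHH17}

\bibitem[ADHH17]{ADHH} D.~Abanin, W.~De Roeck, W.~W.~Ho, F.~Huveneers, \emph{``A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems,''} Commun.\ Math.\ Phys.\ {\bf 354} (2017) 809.

\bibitem[AD21]{AD} D.~Ampelogiannis, B.~Doyon, \emph{``Long-time dynamics in quantum spin lattices: ergodicity and hydrodynamic projections at all frequencies and wavelengths,''} arXiv:2112.12747.

\bibitem[Ar84]{Ar} H.~Araki, \emph{``On the XY-model on two-sided infinite chain,''} Publ.\ Res.\ Inst.\ Math.\ Sci.\ {\bf 20} (1984) 277.

\bibitem[BM83]{BM} D.~D.~Botvich, V.~A.~Malyshev, \emph{``Unitary equivalence of temperature dynamics for ideal and locally perturbed Fermi-gas,''} Commun.\ Math.\ Phys.\ {\bf 91} (1983) 301.

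\bibitem[BKR78]{BKR} O.~Bratteli, A.~Kishimoto, D.~W.~Robinson, \emph{``Stability properties and the KMS condition,''} Commun.\ Math.\ Phys.\ {\bf 61} (1978) 209.

\bibitem[BR97]{BR} O.~Bratteli, D.~W.~Robinson, \emph{``Operator Algebras and Quantum Statistical Mechanics 2,''} Springer (1997).

\bibitem[BDL11]{BDL} S.~Bravyi, D.~P.~DiVincenzo, D.~Loss, \emph{``Schrieffer--Wolff transformation for quantum many-body systems,''} Ann.\ Phys.\ {\bf 326} (2011) 2793.

\bibitem[CS88]{CS} P.~Constantin, J.-C.~Saut, \emph{``Local smoothing properties of dispersive equations,''} J.\ Amer.\ Math.\ Soc.\ {\bf 1} (1988) 413.

\bibitem[CGS15]{CGS} M.~Correggi, A.~Giuliani, R.~Seiringer, \emph{``Validity of the spin-wave approximation for the free energy of the Heisenberg ferromagnet,''} Commun.\ Math.\ Phys.\ {\bf 339} (2015) 279.

\bibitem[CDP17]{CDP} J.~S.~Cotler, D.~Ding, G.~R.~Penington, \emph{``Out-of-time-order operators and the butterfly effect,''} arXiv:1704.02979.

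\bibitem[DFP18]{DFP} N.~Drago, F.~Faldino, N.~Pinamonti, \emph{``On the stability of KMS states in perturbative algebraic quantum field theories,''} Commun.\ Math.\ Phys.\ {\bf 357} (2018) 267.

\bibitem[EN00]{EN} K.-J.~Engel, R.~Nagel, \emph{``One-Parameter Semigroups for Linear Evolution Equations,''} Springer (2000).

\bibitem[Gr00]{Gr} E.~Grenier, \emph{``On the nonlinear instability of Euler and Prandtl equations,''} Comm.\ Pure Appl.\ Math.\ {\bf 53} (2000) 1067.

\bibitem[GS95]{GS} Y.~Guo, W.~A.~Strauss, \emph{``Instability of periodic BGK equilibria,''} Comm.\ Pure Appl.\ Math.\ {\bf 48} (1995) 861.

\bibitem[HKT74]{HKT} R.~Haag, D.~Kastler, E.~B.~Trych-Pohlmeyer, \emph{``Stability and equilibrium states,''} Commun.\ Math.\ Phys.\ {\bf 38} (1974) 173.

\bibitem[KNPP26]{KNPP} M.~Kwa\'snicki, M.~Napi\'orkowski, S.~Petrat, M.~Pietruszka, \emph{``Dynamics of low energy wave packets in the one-dimensional quantum Heisenberg ferromagnet,''} arXiv:2610.17883.

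\bibitem[LO69]{LO} A.~I.~Larkin, Yu.~N.~Ovchinnikov, \emph{``Quasiclassical method in the theory of superconductivity,''} Sov.\ Phys.\ JETP {\bf 28} (1969) 1200.

\bibitem[LP10]{LP} D.~A.~Levin, Y.~Peres, \emph{``P\'olya's theorem on random walks via P\'olya's urn,''} Amer.\ Math.\ Monthly {\bf 117} (2010) 220.

\bibitem[LR72]{LR} E.~H.~Lieb, D.~W.~Robinson, \emph{``The finite group velocity of quantum spin systems,''} Commun.\ Math.\ Phys.\ {\bf 28} (1972) 251.

\bibitem[Li85]{Li} T.~M.~Liggett, \emph{``Interacting Particle Systems,''} Springer (1985).

\bibitem[Ro73]{Ro} D.~W.~Robinson, \emph{``Return to equilibrium,''} Commun.\ Math.\ Phys.\ {\bf 31} (1973) 171.

\bibitem[RT10]{RT} F.~Rousset, N.~Tzvetkov, \emph{``A simple criterion of transverse linear instability for solitary waves,''} Math.\ Res.\ Lett.\ {\bf 17} (2010) 157.

\bibitem[Si84]{Si} B.~Simon, \emph{``Fifteen problems in mathematical physics,''} in Perspectives in Mathematics, Birkh\"auser (1984) 423.

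\bibitem[To93]{To} B.~T\'oth, \emph{``Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet,''} Lett.\ Math.\ Phys.\ {\bf 28} (1993) 75.

\bibitem[XSC20]{XSC} T.~Xu, T.~Scaffidi, X.~Cao, \emph{``Does scrambling equal chaos?,''} Phys.\ Rev.\ Lett.\ {\bf 124} (2020) 140602.

\bibitem[YL20]{YL} C.~Yin, A.~Lucas, \emph{``Quantum operator growth bounds for kicked tops and semiclassical spin chains,''} arXiv:2010.06592.

\end{thebibliography}
\end{document}
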